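# On the injectivity of the quaternionic $p$-adic Langlands correspondence in the de Rham case

Claude

*Autonomous unpublished manuscript*

### Abstract

Let $D$ be the quaternion division algebra over a finite extension $L$ of $\mathbb Q_p$. We prove that the coherent cohomology of the Lubin–Tate tower gives a fully faithful functor from smooth representations of $\mathrm{GL}_2(L)$, of finite length and without one-dimensional constituents, to locally analytic representations of $D^\times$. As an application, let $\rho$ be an absolutely irreducible Galois representation in the completed cohomology of a Shimura curve over $\mathbb Q$ ramified at $p$, whose restriction $\rho_p$ is de Rham with Hodge–Tate weights $0,1$. We show that the $D^\times$-action on the multiplicity space of $\rho$ determines $\rho_p$, unless $\rho_p$ is reducible and potentially crystalline, in which case it determines the semisimplification. In particular, it detects the $\mathcal L$-invariant. This confirms two expectations of Li, Su and Wu.

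## 1 Introduction

Fix a large finite extension $E$ of $\mathbb Q_p$ inside $C=\mathbb C_p$. Colmez's functor recovers a $2$-dimensional Galois representation from the representation of $\mathrm{GL}_2(\mathbb Q_p)$ attached to it [Col10]. Now let $D$ be the quaternion division algebra over $\mathbb Q_p$. Candidates for a correspondence for $D^\times$ were constructed by Knight and by Scholze (cf. [CK17, Sch18]), and their non-vanishing and finite length are known in many cases (cf. [Paš22, DPS23, HW23]). This paper asks whether the $D^\times$-action alone remembers the Galois representation.

Consider the Shimura curves of an indefinite quaternion algebra over $\mathbb Q$ ramified at $p$, with completed cohomology $\tilde H^1(K^p,E)$. For an absolutely irreducible $\rho:\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)\to\mathrm{GL}_2(E)$, put
$$\check\Pi(\rho)=\mathrm{Hom}_{\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)}(\rho,\tilde H^1(K^p,E)).$$
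This is an admissible Banach representation of $D^\times$. Using the methods of Pan [Pan22], Li, Su and Wu [LSW26] described its locally analytic vectors in the de Rham case. They attach the following objects to a $2$-dimensional de Rham representation $\rho_p$ of $\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ with Hodge–Tate weights $0,1$.

- The Weil–Deligne representation $r_p$, and the corresponding smooth representation $\pi_p$ of $\mathrm{GL}_2(\mathbb Q_p)$ over $C$. As in *loc. cit.*, we always assume that $\pi_p$ is irreducible and infinite-dimensional.
- The Jacquet–Langlands transfer $\tau_p$ of $\pi_p$, which is $0$ if $\pi_p$ is a principal series.
- An exact sequence of $D^\times$-representations, which comes from the de Rham complex of the Lubin–Tate tower and depends only on $r_p$:
$$0\to\tau_p\otimes_E D_{\mathrm{dR}}(\rho_p)\to\tilde\tau\to\tau_c\to0.$$
- The quotient $\tau(\rho_p)=\tilde\tau/(\tau_p\otimes\mathrm{Fil})$, where $\mathrm{Fil}\subset D_{\mathrm{dR}}(\rho_p)$ is the Hodge line.

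If $\rho_p$ is the restriction of $\rho$, they prove that $\check\Pi(\rho)^{\mathrm{la}}\hat\otimes_EC$ is a sum of copies of $\tau(\rho_p)$. So the Hodge line is lost when $\tau_p=0$. They expect, and leave open, a positive answer to each of the following questions.

- If $r_p$ is irreducible, does $\tau(\rho_p)$ determine $\rho_p$? In [LSW26, Remark 1.7], the equality $\mathrm{End}(\tau_c)=C$ is named as a missing input.
- If $\pi_p$ is a twist of the Steinberg representation, does $\check\Pi(\rho)^{\mathrm{la}}$ determine the Hodge line, that is, the $\mathcal L$-invariant?

We answer both, and we find all the fibres of $\rho_p\mapsto\tau(\rho_p)$. For related results modulo $p$, see [HW24]. Write $\rho_p\sim\rho_p'$ if $\rho_p\cong\rho_p'$, or if both are reducible and potentially crystalline with isomorphic semisimplifications.

**Theorem 1.0.1.**

1. (Theorem 2.4.1) We have $\mathrm{End}_{D^\times}(\tau_c)=C$.
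2. (Theorem 3.2.1) The space $\mathrm{Hom}_{D^\times}(\tau(\rho_p),\tau(\rho_p'))$ is non-zero if and only if $\rho_p\sim\rho'_p$. It is then a line spanned by an isomorphism.
3. (Corollary 3.2.2) If $\tau_p\ne0$, then $\mathrm{Ext}^1_{D^\times}(\tau_c,\tau_p)\cong D_{\mathrm{dR}}(\rho_p)^*\otimes_EC$, and the class of $\tau(\rho_p)$ spans the annihilator of the Hodge line.

Part 3 is a quaternionic form of Breuil's $\mathrm{Ext}^1$ conjecture [Bre19]. For irreducible $r_p$, the dimension of this group is announced in [LSW26, Remark 1.7].

The main input holds over any finite extension $L$ of $\mathbb Q_p$ and in any weight. Let $(M_K)_K$ be the Lubin–Tate tower of $G=\mathrm{GL}_2(L)$, and let $D$ now be the quaternion division algebra over $L$. For $j\in\mathbb Z$ and a smooth representation $\pi$ of $G$, set
$$A_j(\pi)=\Big(\varinjlim_K H^1_c(M_K,\mathcal O(j))\otimes_C\pi\Big)_G .$$

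**Theorem 1.0.2** (Theorem 2.4.1)**.** If $\pi,\pi'$ have finite length and no one-dimensional constituent, then
$$\mathrm{Hom}_G(\pi,\pi')\xrightarrow{\sim}\mathrm{Hom}_{D^\times}(A_j(\pi),A_j(\pi')).$$

The closest earlier results concern the Drinfeld tower. There, the supercuspidal analogue of Theorem 1.0.1 is known by [DLB17, Din22] for $L=\mathbb Q_p$ and by Su [Su25] for all $L$. Su computes endomorphisms by showing, as in [DLB17], that they are linear over the functions on the upper half plane. He then applies Kohlhaase's theory of equivariant vector bundles [Koh11]. On the Lubin–Tate side the period domain is $\mathbb P^1$, which has only constant functions, and the relevant sheaf has infinite rank. We proceed in three steps.

1. We write $A_j(\pi)$ as the $H^1$ of a sheaf on $\mathbb P^1$ with fibres $\pi$, and we prove that it is Hausdorff.
2. As in Beilinson–Bernstein localization [BB81], the Lie algebra recognizes one fibre inside $A_j(\pi)$. Hence a $D^\times$-map induces a linear map $\pi\to\pi'$. Analytic continuation along the tower shows that this map commutes with $G$.
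3. We control the locally algebraic vectors by wall-crossing. Here Lemmas 2.3.1 and 2.3.2 and Proposition 2.5.2 adapt arguments of [Su25, §2].

Together with the theorem of Li, Su and Wu, this gives the global statement.

**Theorem 1.0.3** (Corollary 3.2.3)**.** Let $\rho,\rho'$ be absolutely irreducible and de Rham at $p$ with Hodge–Tate weights $0,1$. If there is a non-zero continuous $D^\times$-map $\check\Pi(\rho)\to\check\Pi(\rho')$, then $\rho_p\sim\rho_p'$.

**Remark 1.0.4.** We do not treat representations that are not de Rham. The restrictions to $\mathbb Q_p$ and to weights $0,1$ come only from the theorem quoted in Section 3.1. Extensions of that theorem are announced in [LSW26, Remark 1.2], and our local results cover those cases.

### Notations and conventions

In Section 2, $L$ is a finite extension of $\mathbb Q_p$ inside $C$, with uniformizer $\varpi$ and residue field $\mathbb F_q$. We put $G=\mathrm{GL}_2(L)$, $K_0=\mathrm{GL}_2(\mathcal O_L)$ and $\check G=D^\times$. Spaces and representations are over $C$. Morphisms of $\check G$-representations are continuous, and extensions are taken among locally $L$-analytic representations on Hausdorff LB-spaces.

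We use the open mapping theorem and Grothendieck's factorization theorem for LB-spaces [Sch02, §8]. Our spaces are of countable type, so the Hahn–Banach theorem holds for them [PS10, §4.2].

## 2 Coherent cohomology of the Lubin–Tate tower

In this section we describe $A_j(\pi)$ by a Čech complex, apply translation functors to it, and compute morphisms.

### 2.1 The tower and a Čech complex

For $K\subset G$ compact open, let $M_K$ be the Lubin–Tate space of height $2$ and level $K$ over $C$. Let $M_\infty$ be the space at infinite level, with its action of $G\times\check G$. We need the following standard facts.

**(a)** The space $M_{K_0}$ is a disjoint union of open discs indexed by $\mathbb Z$. The period map $\pi_{\mathrm{GM}}:M_\infty\to\mathbb P^1$ is a $\check G$-equivariant pro-étale $G$-torsor, and $M_K=M_\infty/K$. Here $\check G$ acts on $\mathbb P^1$ through $D\otimes_LC\cong \mathrm M_2(C)$.

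**(b)** There are two closed discs $U_0',U_1'$ covering $\mathbb P^1$, each of which is the isomorphic image of a closed disc in $M_{K_0}$ [GH94, §23]. The period map is still an isomorphism on slightly larger closed discs. We call their images $U_0,U_1$, and we write $\tilde U_0,\tilde U_1\subset M_\infty$ for the inverse images of these larger discs. Thus $\tilde U_i\to U_i$ is a $K_0$-torsor, and
$$\pi_{\mathrm{GM}}^{-1}(U_i)=\coprod_{g\in G/K_0}g\tilde U_i.$$

**(c)** The set of connected components of $M_K$ is $L^\times/\det K$. The groups $G$ and $\check G$ act on components through the determinant and the reduced norm [Str08]. So $\mathrm{SL}_2(L)$ acts trivially and $\check G$ acts transitively.

**(d)** Let $\mathcal E$ be a $\mathrm{GL}_2$-equivariant vector bundle on $\mathbb P^1$, and denote its pull-backs by the same letter. Then $H^1_c(M_K,\mathcal E)$ is a Hausdorff countable inductive limit of Banach spaces with compact injective transition maps. Its dual is $H^0(M_K,\mathcal E^\vee\otimes\Omega^1)$ [vdP92]. The action of $\check G$ is locally $L$-analytic (cf. [She20]). Its derivative is given by the differential operators lifted from $\mathbb P^1$.

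For a smooth $G$-representation $\pi$, define
$$A(\pi,\mathcal E)=\Big(\varinjlim_KH^1_c(M_K,\mathcal E)\otimes\pi\Big)_G,$$
with the quotient topology. Thus $A_j(\pi)=A(\pi,\mathcal O(j))$.

For $U\subset\mathbb P^1$ open, let $\mathcal M_\pi(U)$ be the space of functions $s:\pi_{\mathrm{GM}}^{-1}(U)\to\pi$ such that:

- $s(gm)=g\,s(m)$ for all $g\in G$;
- on each quasi-compact open subset, $s$ is a finite sum $\sum f_av_a$, with $v_a\in\pi$ and $f_a$ an analytic function of finite level.

Over $U_i$, the sheaf $\mathcal M_\pi$ is associated with the torsor $\tilde U_i$ and the representation $\pi|_{K_0}$. So it is a direct sum of vector bundles there. Evaluation at a point $m\in M_\infty(C)$ identifies its fibre at $\pi_{\mathrm{GM}}(m)$ with $\pi$.

Put $U_{01}=U_0\cap U_1$, and consider the Čech differential
$$\partial:\ \mathsf C^0=\bigoplus_{i=0,1}(\mathcal M_\pi\otimes\mathcal E)(U_i)\longrightarrow \mathsf C^1=(\mathcal M_\pi\otimes\mathcal E)(U_{01}),\qquad (s_0,s_1)\mapsto s_0-s_1 .$$
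Both terms are exact in $\pi$ and in $\mathcal E$. Let $F\subset\pi$ be a finite-dimensional $K_0$-stable subspace. Let $\mathsf C^0_F$ consist of the pairs such that $s_i$ has values in $F$ on $\tilde U_i$. Let $\mathsf C^1_F$ consist of the sections with values in $F$ on $\tilde U_0\cap\pi_{\mathrm{GM}}^{-1}(U_{01})$. These are Banach spaces, and we give $\mathsf C^i=\bigcup_F\mathsf C^i_F$ the inductive limit topology.

**Lemma 2.1.1.** There is a natural topological isomorphism $A(\pi,\mathcal E)\cong\operatorname{coker}\partial$. For $\pi=C[G/K]$, this space is $H^1_c(M_K,\mathcal E)$.

*Proof.* The images of the $g\tilde U_i$ form a locally finite affinoid covering of $M_K$ with no triple intersections. Its complex of finitely supported Čech cochains computes $H^*_c(M_K,\mathcal E)$. For $\pi=C[G/K]$, taking the coefficient of $1_K$ in $s$ identifies $\mathsf C^\bullet$ with this complex. In the limit over $K$, the cokernel of $\partial$ for $\pi=C_c^\infty(G)$ is therefore $\varinjlim_K H^1_c(M_K,\mathcal E)$.

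For general $\pi$ we have $\mathsf C^\bullet(\pi)=(\mathsf C^\bullet(C_c^\infty(G))\otimes\pi)_G$. The lemma follows, since cokernels commute with coinvariants. ∎

A vector $v\in\pi^K$ defines a map $C[G/K]\to\pi$, and hence a continuous $\check G$-map
$$\iota_v:H^1_c(M_K,\mathcal E)\to A(\pi,\mathcal E).$$
If $v_1,\dots,v_n\in\pi^K$ generate $\pi$, then $\bigoplus\iota_{v_a}$ is a topological quotient map. Indeed, $C[G/K]^n\to\pi$ splits over $K_0$, so the induced map on $\mathsf C^1$ splits.

### 2.2 Separatedness

For the rest of Section 2, $\pi$ and $\pi'$ have finite length and no one-dimensional constituent. So they have no $\mathrm{SL}_2(L)$-invariants or coinvariants. For $e\geq1$, put $H_e=\ker(\mathrm{SL}_2(\mathcal O_L)\to\mathrm{SL}_2(\mathcal O_L/\varpi^e))$. The spaces $\pi^{H_e}$ are finite-dimensional and $K_0$-stable, and their union is $\pi$.

For $W\subset M_{K_0}$, write $\tilde W$ for its inverse image in $M_\infty$. We use the following form of the identity theorem.

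**(∗)** Let $W\subset W'$ be closed discs in $M_{K_0}$, and let $s=\sum f_av_a$ be a vector-valued section of $\mathcal O(j)$ on $\tilde W'$ of finite level. If the values of $s$ on $\tilde W$ lie in a subspace $F$, then all its values lie in $F$.

Indeed, every connected component of a finite étale cover of $W'$ surjects onto $W'$. So it meets the inverse image of $W$ in a non-empty open set.

**Lemma 2.2.1.** The map $\partial$ is injective. Consequently $A(\pi,\mathcal E)$ is exact in $\mathcal E$.

*Proof.* We may assume $\mathcal E=\mathcal O(j)$. An element of $\ker\partial$ is a $G$-equivariant section $s$ on all of $M_\infty$. Its values on $\tilde U_0$ span a finite-dimensional space $F$. By (∗), $F$ is also the span of its values over a whole component of $M_{K_0}$. By (c), $F$ is therefore stable under $\mathrm{SL}_2(L)$.

A finite-dimensional smooth representation of $\mathrm{SL}_2(L)$ is trivial, so $F=0$. Thus $s$ vanishes over one component of $M_{K_0}$, and hence everywhere by $G$-equivariance. Exactness follows from the snake lemma. ∎

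**Proposition 2.2.2.** The space $A_j(\pi)$ is Hausdorff.

*Proof.* *Step 1. For each $F$ there is an $e_0$ such that $\partial s\in\mathsf C^1_F$ implies $s\in\mathsf C^0_{F_0}$, where $F_0=\pi^{H_{e_0}}$.*

Put $t=\mathrm{diag}(\varpi^{-1},\varpi)$, $u=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $\Sigma=\{1,t,t^{-1},ut\}$. For $e\ge2$, the group generated by the $gH_eg^{-1}$ with $g\in\Sigma$ contains $H_{e-1}$. Indeed, it contains $H_e$, the upper and lower unipotent subgroups of $H_{e-1}$, and the $u$-conjugate of the upper one. The images of these three subgroups in $H_{e-1}/H_e=\mathfrak{sl}_2(\mathbb F_q)$ are the lines through
$$\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad\begin{pmatrix}-1&1\\-1&1\end{pmatrix},$$
and these lines span $\mathfrak{sl}_2(\mathbb F_q)$ in every characteristic. Hence
$$g^{-1}v\in\pi^{H_e}\ \text{ for all }g\in\Sigma\quad\Longrightarrow\quad v\in\pi^{H_{e-1}}.\tag{1}$$

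Choose $W\subset M_{K_0}$ with $\tilde W\supset\tilde U_0\cup\tilde U_1$, consisting of one closed disc in each of finitely many components. By (c), we can enlarge these discs to get $W'$ with $g^{-1}\tilde W\subset\tilde W'$ for all $g\in\Sigma$. The set $\tilde W'\cap\pi_{\mathrm{GM}}^{-1}(U_{01})$ is quasi-compact, so it meets only finitely many $g\tilde U_0$. Thus there is an $e_0\geq 1$ such that all elements of $\mathsf C^1_F$ have values in $\pi^{H_{e_0}}$ on this set.

Suppose that $\partial s\in\mathsf C^1_F$. Then $s_0$ and $s_1$ glue to a section on $\tilde W'$ with values in $\pi/\pi^{H_{e_0}}$. Let $e\ge e_0$ be minimal such that $s_0$ and $s_1$ have values in $\pi^{H_e}$ wherever they are defined on $\tilde W$. By (∗), applied to the glued section, the same holds on $\tilde W'$. For $m\in\tilde W\cap\pi_{\mathrm{GM}}^{-1}(U_i)$ and $g\in\Sigma$, we get
$$g^{-1}s_i(m)=s_i(g^{-1}m)\in\pi^{H_e}.$$
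If $e>e_0$, then (1) contradicts the minimality of $e$. So $e=e_0$.

*Step 2. The kernel of $\mathsf C^1_F\to A_j(\pi)$ is closed.*

Choose $F_1\supset F$ with $\partial\mathsf C^0_{F_0}\subset\mathsf C^1_{F_1}$. By Step 1, it suffices to show that $\partial\mathsf C^0_{F_0}$ is closed in $\mathsf C^1_{F_1}$.

Let $\kappa$ be the operator on $\mathsf C^0_{F_0}$ that restricts each $s_i$ to the smaller disc $U_i'$. It is a limit of operators of finite rank. A point of $U_0$ lies in $U_0'$ or in $U_1'\cap U_{01}$, and on the latter set $s_0=s_1+\partial s$. The same reasoning applies to $U_1$. Hence there is a constant $b>0$ with
$$\|s\|\le b\max(\|\kappa s\|,\|\partial s\|)\qquad(s\in\mathsf C^0_{F_0}).$$
Take $\kappa_0$ of finite rank with $\|\kappa-\kappa_0\|<1/b$. On $\ker\kappa_0$ we have $\|s\|\le b\|\partial s\|$, so $\partial(\ker\kappa_0)$ is closed. It has finite codimension in $\partial\mathsf C^0_{F_0}$, which is therefore closed as well.

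*Step 3. Conclusion.*

Steps 1 and 2 remain valid, with the same $e_0$, over an algebraically closed and spherically complete extension $C'$ of $C$. The Banach space $Y=\mathsf C^1_{F_1}/\partial\mathsf C^0_{F_0}$ injects into $Y\hat\otimes C'$. So an element of $\mathsf C^1_F$ that becomes a coboundary over $C'$ is already one over $C$. Thus $A_j(\pi)$ injects continuously into its analogue over $C'$, and we may work over $C'$.

Write $A_j(\pi)$ as a quotient of $X=H^1_c(M_K,\mathcal O(j))^n$, and write $X=\varinjlim X_r$ as in (d). By Lemma 2.1.1, $X$ is also a countable union of Banach quotients of the spaces $\mathsf C^1_F$ attached to $C'[G/K]^n$. By Grothendieck's factorization theorem, each $X_r$ maps continuously into one of these quotients. Step 2 now shows that $N_r=\ker(X_r\to A_j(\pi))$ is closed.

Therefore $A_j(\pi)=\varinjlim X_r/N_r$ is an inductive limit of Banach spaces with compact injective transition maps. Such a limit is Hausdorff [Sch02, §16]. ∎

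In particular, $A_j(\pi)$ is a locally $L$-analytic representation of $\check G$. Morphisms between such representations commute with $\mathfrak g=\mathfrak{sl}_2(C)\subset D\otimes_LC$.

### 2.3 Translation and wall-crossing

Let $V=H^0(\mathbb P^1,\mathcal O(1))$. We omit twists by powers of $\det V$ from the notation, since they are trivial on $\mathfrak g$ and independent of $\pi$. For example, we write $\Omega^1=\mathcal O(-2)$. We also abbreviate $A_j(\pi)$ to $A_j$.

The Casimir element $\mathfrak c=h^2+2u^+u^-+2u^-u^+$ acts on $\mathcal O(j)$, and hence on $A_j$, by $c_j=j(j+2)$. By Lemma 2.2.1, the Euler sequence gives an exact sequence
$$0\to A_{j-1}\to V\otimes A_j\xrightarrow{\ \mu\ }A_{j+1}\to0,\tag{2}$$
where $\mu$ is multiplication of sections. More generally, $\mathrm{Sym}^kV\otimes A_j$ has a filtration with graded pieces $A_{j-k},A_{j-k+2},\dots,A_{j+k}$. The first of these is a subobject and the last is a quotient.

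We call a $\mathfrak g$-module *locally finite* if it is a sum of finite-dimensional submodules.

**Lemma 2.3.1.** Let $k\ge0$.

1. The $\mathfrak g$-module $A_{-k-2}$ has no non-zero locally finite submodule, and $A_k$ has no non-zero locally finite quotient.
2. There is a strict exact sequence, natural in $\pi$,
$$0\to Z_k(\pi)\to A_k\xrightarrow{\ d\ }A_{-k-2}\to0,$$
in which $Z_k(\pi)$ is locally finite. For $k=0$, the map $d$ is induced by the exterior derivative.

*Proof.* (1) Put $S=\mathrm{Sym}^{k+1}V$. Then $A_{-k-2}$ is a submodule of $S\otimes A_{-1}$, and $A_k$ is a quotient of it. Let $N$ be locally finite. The operator $\mathfrak c+1$ is bijective on $S^*\otimes N$ and zero on $A_{-1}$. So there is no non-zero map between these two modules in either direction. By adjunction, the same holds for $N$ and $S\otimes A_{-1}$.

(2) First let $k=0$. An element of $\mathfrak g$ acts on $\mathcal O$ as $d$ followed by contraction with a vector field. So $\mathfrak g$ kills $Z_0(\pi)=\ker d$.

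The cokernel of $H^1_c(M_K,\mathcal O)\to H^1_c(M_K,\Omega^1)$ is $H^2_{\mathrm{dR},c}(M_K)$, which has a basis indexed by the connected components [GK00]. By (c), $\mathrm{SL}_2(L)$ acts trivially on the limit of these spaces. Since $\pi$ has no $\mathrm{SL}_2(L)$-coinvariants, $d$ is surjective. It is strict by the open mapping theorem.

For general $k$, tensor this sequence with $\mathrm{Sym}^kV$ and take the generalized $c_k$-eigenspace of $\mathfrak c$. We have $c_j=c_k$ only for $j=k$ and $j=-k-2$. So the three terms become $\mathrm{Sym}^kV\otimes Z_0(\pi)$, $A_k$ and $A_{-k-2}$. ∎

The representation $V\otimes A_{-1}$ is the wall-crossing of $A_0$. The calculation in the next lemma is that of [Su25, Proposition 2.3.3], and it goes back to [Pan22].

**Lemma 2.3.2.** The image of $\mathfrak c$ on $V\otimes A_{-1}$ is the kernel of $\mu:V\otimes A_{-1}\to A_0$.

*Proof.* Let $x_1,x_2$ be a basis of $V$. View local sections of $\mathcal O(-1)$ as functions of $x_1,x_2$ that are homogeneous of degree $-1$. Expanding the coproduct of $\mathfrak c$ gives $\mathfrak c=4(P+1)$ on $V\otimes\mathcal O(-1)$, where $P(x_b\otimes f)=\sum_ax_a\otimes x_b\,\partial f/\partial x_a$. Hence
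$$\mathfrak c(x_1\otimes f_1+x_2\otimes f_2)=4\sum_ax_a\otimes\frac{\partial(x_1f_1+x_2f_2)}{\partial x_a}.$$
So $\mathfrak c$ is $4\,d\circ\mu$ followed by the inclusion of $\Omega^1=\ker\mu$. This identity of differential operators lifts to the tower. The lemma follows, because $\mu:V\otimes A_{-1}\to A_0$ and $d:A_0\to A_{-2}$ are surjective. ∎

### 2.4 Full faithfulness

Fix $y\in U_0(C)\setminus U_1$ and a point $m\in\tilde U_0(C)$ above it. Fix a non-zero $x\in V$ vanishing at $y$, and a basis of the fibre of $\mathcal O(1)$ at $y$.

Multiplication by $x$ embeds the Čech complex of $\mathcal M_\pi(j)$ into that of $\mathcal M_\pi(j+1)$. The cokernel is the fibre at $y$, placed in degree $0$, and we identify it with $\pi$ by evaluation at $m$. This gives a connecting map
$$\delta:\pi\to A_j(\pi).$$
Explicitly, $\delta(v)$ is the class of $s/x$, where $s\in\mathcal M_\pi(j+1)(U_0)$ is any section with $s(m)=v$. The map $\delta$ is defined for every smooth representation, and it is natural. Under our assumption on $\pi$, Lemma 2.2.1 and the snake lemma give
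$$\delta:\pi\xrightarrow{\ \sim\ }\ker\big(x:A_j(\pi)\to A_{j+1}(\pi)\big).\tag{3}$$

**Theorem 2.4.1.** For every $j\in\mathbb Z$, the map
$$\mathrm{Hom}_G(\pi,\pi')\to\mathrm{Hom}_{\check G}(A_j(\pi),A_j(\pi'))$$
is bijective. In particular, $\mathrm{End}_{\check G}(A_j(\pi))=C$ if $\pi$ is irreducible.

*Proof.* Injectivity follows from (3). Let $\phi:A_j(\pi)\to A_j(\pi')$ be a morphism. We first assume $j\ne-1$.

*Step 1. Construction of a linear map $f:\pi\to\pi'$.* We have $c_{j+1}-c_{j-1}=4(j+1)\neq0$. So the kernel of $\mu$ in (2) is the kernel of $\mathfrak c-c_{j-1}$. For $\xi\in A_j$, it follows that
$$x\xi=0\iff(\mathfrak c-c_{j-1})(x\otimes\xi)=0.$$
The condition on the right is preserved by $\phi$. By (3), there is a unique linear map $f:\pi\to\pi'$ with $\phi\circ\delta=\delta\circ f$.

*Step 2. The $\check G$-orbit of $\delta(1_K)$ spans a dense subspace of $H^1_c(M_K,\mathcal O(j))$.* By the residue formula, the pairing of $\delta(1_K)$ with $\omega\in H^0(M_K,\mathcal O(-j-2))$ is a non-zero multiple of the value of $\omega$ at the image of $m$.

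Suppose that $\omega$ kills the closed span of the orbit. This span is $\mathfrak g$-stable, and $\mathfrak g$ spans the tangent space of $M_K$ at every point. So $\omega$ vanishes to infinite order at every $\check G$-translate of the image of $m$. By (c), these translates meet all connected components. Hence $\omega=0$, and the Hahn–Banach theorem gives the claim.

*Step 3. Equivariance of $f$.* Let $v\in\pi$, and choose $K$ fixing both $v$ and $f(v)$. The continuous $\check G$-maps
$$\phi\circ\iota_v,\ \ \iota_{f(v)}:\ H^1_c(M_K,\mathcal O(j))\to A_j(\pi')$$
both send $\delta(1_K)$ to $\delta(f(v))$. They are equal by Step 2 and Proposition 2.2.2.

Now evaluate them at $\delta(1_{gK})$ for $g\in G$. By naturality of $\delta$, the first gives $\phi(\delta(gv))=\delta(f(gv))$ and the second gives $\delta(gf(v))$. So $f$ is $G$-equivariant. The images of the maps $\iota_v$ span $A_j(\pi)$, and hence $\phi=A_j(f)$.

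*Step 4. The case $j=-1$.* By Lemma 2.3.2, $1\otimes\phi$ respects the kernels of $\mu$. So it induces a morphism $A_0(\pi)\to A_0(\pi')$, which equals $A_0(f)$ for some $f$ by the case already proved. Then the image of $\phi-A_{-1}(f)$ is killed by multiplication by every element of $V$. The map $A_{-1}(\pi')\to V^*\otimes A_0(\pi')$ is injective by Lemma 2.2.1. Hence $\phi=A_{-1}(f)$. ∎

### 2.5 Quotients by locally algebraic vectors

**Theorem 2.5.1.** Let $k\ge0$, and let $Z\subset Z_k(\pi)$ and $Z'\subset Z_k(\pi')$ be closed $\check G$-stable subspaces. Then
$$\mathrm{Hom}_{\check G}\big(A_k(\pi)/Z,\ A_k(\pi')/Z'\big)=\{f\in\mathrm{Hom}_G(\pi,\pi'):A_k(f)(Z)\subset Z'\}.$$
In particular, if $\pi=\pi'$ is irreducible, this space is $C$ when $Z\subset Z'$ and is $0$ otherwise.

*Proof.* It suffices to show that every morphism $\phi:A_k(\pi)\to A_k(\pi')/Z'$ is induced by a unique $f$.

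By Lemma 2.3.1(1), the map $d\circ\phi:A_k(\pi)\to A_{-k-2}(\pi')$ kills $Z_k(\pi)$. So it factors through $A_{-k-2}(\pi)$. By Theorem 2.4.1, there is a unique $f$ with $d\circ\phi=A_{-k-2}(f)\circ d$.

The difference between $\phi$ and the map induced by $f$ then takes values in $Z_k(\pi')/Z'$, which is locally finite. So this difference is zero, again by Lemma 2.3.1(1). ∎

Next we show that $A_0(\pi)$ is the universal extension of $A_{-2}(\pi)$ by smooth representations.

**Proposition 2.5.2.** Let $N$ be a finite-dimensional smooth representation of $\check G$. Pushing out the sequence of Lemma 2.3.1(2) gives an isomorphism
$$\mathrm{Hom}_{\check G}(Z_0(\pi),N)\xrightarrow{\sim}\mathrm{Ext}^1_{\check G}(A_{-2}(\pi),N).$$

*Proof.* If the push-out along $\alpha:Z_0(\pi)\to N$ splits, then $\alpha$ extends to $A_0$. So $\alpha=0$ by Lemma 2.3.1(1).

For surjectivity, let $0\to N\to Q\to A_{-2}\to0$ be an extension. We must lift $d:A_0\to A_{-2}$ to a map $A_0\to Q$.

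Let $T(X)$ be the generalized $(-1)$-eigenspace of $\mathfrak c$ on $V^*\otimes X$, and let $\varepsilon_X:V\otimes T(X)\to X$ be the contraction. On the representations considered here, $T$ is exact, and it kills $N$ and $Z_0(\pi)$. Hence
$$T(Q)\cong T(A_{-2})\cong T(A_0)=A_{-1}.$$
Moreover $\varepsilon_{A_0}=\mu$. By naturality, $\varepsilon_Q:V\otimes A_{-1}\to Q$ lifts $d\circ\mu$.

The action of $\mathfrak c$ on $Q$ factors through a map $A_{-2}\to N$. This map is zero by Lemma 2.3.1(1), since $A_{-2}$ is a quotient of $A_0$. So $\varepsilon_Q$ kills the image of $\mathfrak c$, which is $\ker\mu$ by Lemma 2.3.2. Thus $\varepsilon_Q$ descends to the required lift. ∎

## 3 Applications to the $p$-adic Langlands correspondence for $D^\times$

### 3.1 The representations of Li, Su and Wu

From now on $L=\mathbb Q_p$. We use the normalizations of [LSW26], in which the cyclotomic character has Hodge–Tate weight $-1$. Let $\rho_p,r_p,\pi_p,\tau_p$ be as in the introduction. By definition,
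$$\tilde\tau=A(\pi_p,\mathcal O),\qquad\tau_c=A(\pi_p,\Omega^1).$$

Recall that $r_p$ is equivalent to the $(\varphi,N,\mathrm{Gal})$-module of $\rho_p$. This module determines the vector space $D_{\mathrm{dR}}(\rho_p)$. Together with the Hodge line, it determines $\rho_p$. If $\tau_p\neq0$, then $r_p$ has only scalar automorphisms. In that case the Hodge lines of all $\rho_p$ with a given $r_p$ are points of one projective line.

We use the following results from [LSW26, §1 and Theorem 1.1].

**Theorem 3.1.1** (Li–Su–Wu)**.**

1. The kernel of $d:\tilde\tau\to\tau_c$ is canonically $\tau_p\otimes_ED_{\mathrm{dR}}(\rho_p)$, where $D_{\mathrm{dR}}(\rho_p)$ is the unfiltered space attached to $r_p$.
2. Put $\tau(\rho_p)=\tilde\tau/(\tau_p\otimes\mathrm{Fil})$. Suppose that $\rho$ is absolutely irreducible, that $\check\Pi(\rho)\ne0$, and that its restriction $\rho_p$ is de Rham with Hodge–Tate weights $0,1$. Then $\rho$ comes from a classical automorphic form, and for some $n\ge1$ there is a topological $D^\times$-isomorphism
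$$\check\Pi(\rho)^{\mathrm{la}}\hat\otimes_EC\cong\tau(\rho_p)^{\oplus n}.$$

In the situation of part 2, $\pi_p$ is a local component of a cuspidal representation. So it is irreducible and infinite-dimensional.

### 3.2 Recovering the Galois representation

**Theorem 3.2.1.** The space $\mathrm{Hom}_{D^\times}(\tau(\rho_p),\tau(\rho'_p))$ is non-zero if and only if $\rho_p\sim\rho_p'$. In that case it is a line spanned by an isomorphism.

*Proof.* By Theorem 2.5.1, this space embeds in $\mathrm{Hom}_G(\pi_p,\pi_p')$. So it has dimension at most $1$.

Suppose that $\rho_p\sim\rho_p'$. Then either $\rho_p\cong\rho_p'$, or $\pi_p\cong\pi_p'$ is a principal series and $\tau_p=0$. In both cases $\tau(\rho_p)\cong\tau(\rho'_p)$. This representation is non-zero, because its quotient $\tau_c$ is non-zero by (3).

Conversely, suppose that the space is non-zero. Then $\pi_p\cong\pi_p'$, so $r_p$ and $r_p'$ have the same Frobenius semisimplification. We may enlarge $E$.

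*The case $\tau_p\ne0$.* Here $r_p$ and $r_p'$ are Frobenius semisimple, so we may identify them. Theorem 2.5.1 gives $\tau_p\otimes\mathrm{Fil}\subset\tau_p\otimes\mathrm{Fil}'$. Hence $\mathrm{Fil}=\mathrm{Fil}'$, and $\rho_p\cong\rho'_p$.

*The case $\tau_p=0$.* Both representations are potentially crystalline, and the common semisimplification of $r_p$ and $r_p'$ is a sum of characters $\chi_1\oplus\chi_2$. By weak admissibility, their slopes are non-negative and add up to $1$. Moreover, the Hodge line cannot be a stable line of slope less than $1$. There are three possibilities.

- The slopes are $0$ and $1$. The stable line of slope $0$ is then a weakly admissible subobject. So $\rho_p$ and $\rho_p'$ are reducible, and their semisimplifications are determined by $\chi_1$ and $\chi_2$.
- Both slopes are less than $1$, and $\chi_1\ne\chi_2$. The Hodge line avoids the two stable lines. The automorphisms of $\chi_1\oplus\chi_2$ act transitively on the remaining lines, so $\rho_p\cong\rho_p'$.
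- We have $\chi_1=\chi_2$. The Hodge line is not stable, so both $r_p$ and $r'_p$ are the unique non-split self-extension of $\chi_1$. Its automorphisms act transitively on the non-stable lines, so $\rho_p\cong\rho_p'$.

In each case $\rho_p\sim\rho'_p$. ∎

**Corollary 3.2.2.** Suppose that $\tau_p\neq0$. Then $\mathrm{Ext}^1_{D^\times}(\tau_c,\tau_p)\cong D_{\mathrm{dR}}(\rho_p)^*\otimes_EC$, and the class of $\tau(\rho_p)$ spans the annihilator of $\mathrm{Fil}$. Two non-split extensions are isomorphic as representations if and only if their classes are proportional.

*Proof.* The first statement follows from Proposition 2.5.2, Theorem 3.1.1(1) and Schur's lemma. The extension attached to a non-zero linear form $\lambda$ is $\tilde\tau/(\tau_p\otimes\ker\lambda)$. So the second statement follows from Theorem 2.5.1. ∎

**Corollary 3.2.3.** Let $\rho$ and $\rho'$ be as in Theorem 3.1.1(2), possibly for different quaternion algebras and tame levels. If $\mathrm{Hom}_{D^\times}(\check\Pi(\rho),\check\Pi(\rho'))\ne0$, then $\rho_p\sim\rho_p'$.

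In particular, the $D^\times$-representation $\check\Pi(\rho)$ always determines the semisimplification of $\rho_p$. It determines $\rho_p$ itself if $\rho_p$ is irreducible or is not potentially crystalline. For semistable non-crystalline $\rho_p$, it determines the Fontaine–Mazur $\mathcal L$-invariant.

*Proof.* Locally analytic vectors are dense in an admissible Banach representation [ST03, Theorem 7.1]. So a non-zero morphism restricts to a non-zero morphism $\check\Pi(\rho)^{\mathrm{la}}\to\check\Pi(\rho')^{\mathrm{la}}$, and this stays non-zero over $C$. By Theorem 3.1.1(2), one of its components is a non-zero morphism $\tau(\rho_p)\to\tau(\rho_p')$. Now apply Theorem 3.2.1. ∎
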